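# The rate in Pansu's theorem: exponent 1/r in general, order 1/log r for stratified groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Breuillard and Le Donne proved that rescaled Cayley graphs of a nilpotent group of class $r\ge3$ converge to the asymptotic cone at rate $n^{-2/(3r)}$. They conjectured the rate $n^{-1/2}$. We show that the optimal exponent over all groups of class $r$ is exactly $1/r$. For stratified groups we prove a much faster rate, whose optimal exponent is asymptotic to $2.678\ldots/\log r$. It equals $1/2$ for $2\le r\le4$ and $(r-1)/(3r-6)$ for odd $r$ with $5\le r\le21$. The faster rate comes from a comparison theorem for asymptotic metrics that holds in every nilpotent group.

## 1. Introduction

### Setting

Let $\Gamma$ be a finitely generated torsion-free nilpotent group of class $r\ge2$. Let $S=S^{-1}\ni1$ be a finite generating set, with word metric $\rho_S$. Let $G$ be the Malcev completion, $\mathfrak g=\mathfrak g_1\supset\mathfrak g_2\supset\cdots$ the lower central series of its Lie algebra, and $G_k=\exp\mathfrak g_k$. We identify $G$ with $\mathfrak g$ when convenient.

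Choose complements $\mathfrak g_k=V_k\oplus\mathfrak g_{k+1}$. Let $\pi:G\to V_1$ be the abelianization, and let $\delta_t$ act by $t^k$ on $V_k$. The law $x*y=\lim_{t\to\infty}\delta_{1/t}(\delta_tx\cdot\delta_ty)$ defines a Carnot group $G_\infty$. The norm on $V_1$ with unit ball $P=\operatorname{conv}\pi(S)$ defines left-invariant sub-Finsler metrics $d_\infty$ on $G_\infty$ and $d_P$ on $G$. Pansu [P] proved that
$$\mathcal D_n:=d_{GH}\big((S^n,\tfrac1n\rho_S),\,(B_\infty(1),d_\infty)\big)\to0,$$
where $B_\infty(R)$ is the closed $d_\infty$-ball about $1$. He also proved $|S^n|\sim c_Sn^D$, where $D=\sum k\dim V_k$.

We call $\Gamma$ *stratified* if the complements can be chosen with $[V_i,V_j]\subset V_{i+j}$. We then choose them so, and $G_\infty=G$. Free nilpotent groups and unitriangular groups are examples.

A *standard metric* is a word metric on a lattice of $G$, or a left-invariant sub-Finsler metric on $G$. Its *body* is $\operatorname{conv}\pi(\Sigma)$, where $\Sigma$ is its closed unit ball about $1$.

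### Previous results

Breuillard and Le Donne [BL] proved that $\mathcal D_n=O(n^{-2/(3r)})$ for $r\ge3$, and obtained the sharp rate $n^{-1/2}$ for $r=2$. For metrics with the same body they bounded the difference at distance $n$ by $O(n^{1-\alpha})$. Here $\alpha=2/(3r)$ for a word metric and a sub-Finsler metric, and $\alpha=1/r$ for two sub-Finsler metrics. They conjectured the exponent $1/2$ both for $\mathcal D_n$ and for the last comparison, and reported having checked the latter for $r\le4$.

Gianella [Gi] improved the exponent in the volume estimate to $1/r$, that is, $|S^n|=c_Sn^D+O(n^{D-1/r})$ (we quote this from [Bo]). For $r=2$, Stoll [St] had obtained $O(n^{D-1})$. Bodart [Bo] disproved the conjecture of [BL] that $\rho_S$ is at bounded distance from the Stoll metric.

On the Lie group there is an estimate
$$|d_P(x,y)-d_\infty(x,y)|\le Cn^{1-\kappa}\qquad(x,y\in B_\infty(n),\ n\ge1).\tag{1}$$
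It always holds with $\kappa=1/r$, and trivially with $\kappa=1$ in the stratified case. Le Donne, Nicolussi Golo and Tettamanti [LNT, Theorem 1.1] prove it with an algebraically defined $\kappa\ge1/r$. They also state that the exponent $1/r$ is sharp in general for comparing a sub-Finsler metric with $d_\infty$ through such a linear identification. That does not give a lower bound for Gromov–Hausdorff distances. Stronger results for special cases in class $2$ are in [T, LNNR].

Thus, to our knowledge, no exponent better than $1/r$ was known for arbitrary word metrics in any class $r\ge3$, even for stratified groups.

### New results

A *chain* is a sequence of integers $2=k_0<k_1<\dots<k_m\le r$ with $m\ge0$ and $k_i>2k_{i-1}$. Its *value* is
$$2+\sum_{i=1}^m\beta_i,\qquad\beta_i=\frac{k_i-2k_{i-1}}{k_i-1}\in(0,1).$$
Let $\theta_r$ be the largest value of a chain. Let $\theta_r^{\rm odd}$ be the largest value of a chain with $k_1,\dots,k_m$ odd. Lemma 2.1 shows that both equal $c_*\log r+O(1)$, where $1/c_*=2.678\ldots$, and that $1/\theta_r>1/r$ for all $r\ge3$.

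| $r$ | 3 | 4 | 5 | 7 | 9 | 21 |
|---|---|---|---|---|---|---|
| $1/\theta_r=1/\theta_r^{\rm odd}$ | 1/2 | 1/2 | 4/9 | 2/5 | 8/21 | 20/57 |

**Theorem A.** *Let $G$ be any simply connected nilpotent Lie group of class $r\ge2$. Let $d,d'$ be standard metrics with the same body. Then, wherever both are defined,*
$$|d(1,g)-d'(1,g)|\le C\,(1+d(1,g))^{1-1/\theta_r}.$$

**Theorem B.** *If $\Gamma$ is stratified, then for every $S$,*
$$\mathcal D_n=O(n^{-1/\theta_r}),\qquad|S^n|=c_Sn^D+O(n^{D-1/\theta_r}).$$
*For arbitrary $\Gamma$, both estimates hold with $1/\theta_r$ replaced by $\min(\kappa,1/\theta_r)$, for any $\kappa$ satisfying (1). In particular they hold with exponent $1/r$.*

**Theorem C.** *Let $F$ be the free nilpotent Lie group of rank $3$ and class $r\ge2$. There is $c>0$ such that the following hold for all large $n$.*

1. *For some lattice of $F$ and generating set $S$, there are elements $g_n$ with $\rho_S(1,g_n)=n$ and $d_\infty(1,g_n)\ge n+cn^{1-1/\theta_r^{\rm odd}}$.*
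2. *For some lattice of $F\times\mathbb R$ and generating set $S$, we have $\mathcal D_n\ge cn^{-1/\theta_r^{\rm odd}}$.*

**Theorem D.** *For every $r\ge3$ there are $(\Gamma,S)$ of class $r$ and $c>0$ with $\mathcal D_n\ge cn^{-1/r}$ for all large $n$.*

So the conjectured rate $n^{-1/2}$ fails in every class $r\ge3$, and among stratified groups it holds exactly when $r\le4$. The exponent $1/\theta_r$ in Theorem A, and in the stratified bound for $\mathcal D_n$, is optimal for $r\le4$ and for odd $r\le21$. For other $r$ we determine the reciprocal of the optimal exponent only up to an absolute additive constant. We do not claim that the volume estimate is optimal.

Several ingredients have precedents. Cutting geodesics into blocks is used in [BL, Bo]. Thinning a sum by Carathéodory's theorem is standard in cubature. The positivity of integrals $\int y^2dx$ is the classical source of rigid abnormal curves [M]. The perturbed generator in Theorem C follows the class 2 example of [BL]. The groups in Theorem D are central products studied for their Dehn functions in [LPT].

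## 2. Preliminaries

Implied constants depend only on the group, the metrics and the fixed choices. Fix a norm on $\mathfrak g$, and write $y_j$ for the $V_j$-component of $y$. We use the following standard facts.

**(F1)** Every standard metric satisfies $1+d(1,e^y)\asymp1+\sum_j|y_j|^{1/j}$ [Gu].

**(F2)** If $\Gamma$ is a lattice, then $\Gamma\cap G_k$ is cocompact in $G_k$. If $\mathfrak g$ has a rational structure, finitely many rational points whose projections span $V_1$ generate a lattice [R, Ch. II].

**(F3)** If a finite set generates a nilpotent Lie algebra, there is a sequence $v_1,\dots,v_q$ from that set such that $t\mapsto e^{t_1v_1}\cdots e^{t_qv_q}$ is a submersion on a dense open subset of $\mathbb R^q$. Indeed, the images of these countably many polynomial maps cover the group, so Sard's theorem applies.

For $\ell\ge1$ put $\|y\|_\ell=\sum_j\ell^{-j}|y_j|$. Since $[V_i,V_j]\subset\mathfrak g_{i+j}$, we have $\|[x,y]\|_\ell\lesssim\|x\|_\ell\|y\|_\ell$ uniformly in $\ell$. This gives two more facts, with constants independent of $q$ and $\ell$.

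**(F4)** Suppose $\omega=\sum_{i=1}^q\|x_i\|_\ell=O(1)$. Then $\operatorname{Ad}(e^{x_1}\cdots e^{x_q})$ has operator norm $O(1)$ for $\|\cdot\|_\ell$, and
$$\log(e^{x_1}\cdots e^{x_q})=\sum x_i+y,\qquad\|y\|_\ell\lesssim\omega^2.$$
If all $x_i\in\mathfrak g_k$, then $y\in\mathfrak g_{2k}$. Here we use that the coefficients of brackets of length at most $r$ in the Baker–Campbell–Hausdorff formula for $q$ factors are bounded independently of $q$.

**(F5)** If $y\in\mathfrak g_k$ and $\|y\|_\ell=O(1)$, then $e^y=e^{z_k}\cdots e^{z_r}$ with $z_j\in V_j$ and $\|z_j\|_\ell\lesssim\|y\|_\ell$. To see this, split off one layer at a time using (F4).

**Lemma 2.1.** *Let $c_*=\max_{\lambda>2}(1-2/\lambda)/\log\lambda$. Both $\theta_r$ and $\theta_r^{\rm odd}$ equal $c_*\log r+O(1)$, and $\theta_r<r$ for $r\ge3$. Moreover $\theta_r=2$ for $r\le4$, and $\theta_r=(3r-6)/(r-1)$ for $5\le r\le21$. Finally, $\theta_r^{\rm odd}=\theta_r$ for $r\le4$ and for odd $r\le21$.*

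*Proof.* We have
$$0\le\beta_i-(1-2k_{i-1}/k_i)\le1/(k_i-1)\le2^{-i-1}.$$
Since $1-2k_{i-1}/k_i\le c_*\log(k_i/k_{i-1})$, summing gives $\theta_r\le\frac52+c_*\log(r/2)$.

The maximum defining $c_*$ is attained at $\lambda_*=5.356\ldots$. For $i\ge1$ take $k_i$ to be the least odd integer $\ge2\lambda_*^i$, as long as this is at most $r$. Then $\beta_i=c_*\log\lambda_*+O(2^{-i})$ and $m=\log r/\log\lambda_*+O(1)$. This gives the lower bound for $\theta_r^{\rm odd}$.

Every chain has value at most $2+m$ and satisfies $r\ge2+3m$. Hence $\theta_r<r$ for $r\ge3$, and $m=0$ when $r\le4$.

If $5\le r\le21$ then $m\le2$, and it is best to take $k_m=r$. The chain $(2,k,r)$ is no better than $(2,r)$ exactly when $(r-1)(k-4)\le(2k-4)(k-1)$. This holds because
$$(2k-4)(k-1)-20(k-4)=2(k-6)(k-7)\ge0$$
for integers $k$. The chain $(2,r)$ has the stated value. ∎

## 3. Upper bounds

### Proof of Theorem A

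Let $\Lambda$ be the group on which $d'$ is defined, so $\Lambda$ is a lattice or $G$. Let $\Sigma$ be the closed unit ball of $d'$. For $g\ne1$ put
$$n=\lceil d(1,g)\rceil,\qquad\eta=n^{-1/\theta_r},\qquad\ell_k=\eta^{-\theta_k}\quad(2\le k\le r).$$
By symmetry and (F1), it suffices to write $g$ as a product of $n+O(\eta n)$ elements of $\Sigma$.

We have $\eta^{-2}=\ell_2\le\dots\le\ell_r=n$. If $j>2k$, appending $j$ to an optimal chain for $\theta_k$ gives $\theta_j\ge\theta_k+(j-2k)/(j-1)$. This also holds for $j=2k$, by monotonicity. Therefore
$$\eta^{2k}\ell_k^{j-1}\le\eta^j\ell_j^{j-1}\qquad(2k\le j\le r).\tag{2}$$
Put $M_{k,j}=n\min(\eta^j\ell_j^{j-1},\ell_k^{j-1})$. These numbers are at least $n$, and are nondecreasing in both $k$ and $j$.

A *word* is a formal product of *letters* $s\in\Sigma$ and *errors* $e^z$, where $z\in V_j$ for some $j\ge2$. Such an error has *level* $j$ and *mass* $|z|$. An error can be subdivided into errors of mass at most $1$ without changing the total mass. We prove the following for $k=2,\dots,r+1$.

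> $(W_k)$ We have $g=Wh$, where $h$ is bounded and $W$ is a word with at most $n+O(\eta n)$ letters. All errors in $W$ have level at least $k$, and those of level $j$ have total mass $O(M_{k,j})$.

The statement $(W_{r+1})$ proves the theorem. In that case $W$ has no errors, so $h$ is a bounded element of $\Lambda$.

**The case $k=2$.** Write $g=g_1\cdots g_n$ with $d(1,g_i)\le1$. We choose $s_i\in\Sigma$ so that the vectors $u_i=\sum_{j\le i}(\pi g_j-\pi s_j)$ are bounded.

If $\Lambda=G$, then $\pi(\Sigma)$ is the whole body, and we take $\pi s_i=\pi g_i$. Otherwise write $\pi g_i=\sum_{s\in\Sigma}\lambda_{i,s}\pi s$ as a convex combination, and keep a counter for each $s$, starting at $0$. At step $i$, add $\lambda_{i,s}$ to the counter of each $s$. Then choose $s_i$ with the largest counter, and subtract $1$ from that counter. After each step the counters exceed $-1$ and sum to $0$. So they are bounded, and hence so is $u_i$.

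Now $e^{u_{i-1}}g_ie^{-u_i}=s_ic_i$ with $c_i\in G_2$ bounded. Thus $g=s_1c_1\cdots s_nc_ne^{u_n}$, and (F5) gives $(W_2)$.

Assume $(W_k)$ with $k\le r$, and write $\ell=\ell_k$.

**Step 1: concentrate the errors of level $k$.** Subdivide all errors so that they have mass at most $1$. Give each factor of $W$ a weight:

- a letter has weight $1/\ell$;
- an error $e^z$ of level $k$ has weight $|z|/(\eta\ell)^k$;
- an error $e^z$ of level $j>k$ has weight $|z|/\ell^j$.

Each weight is at most $1$, and the total is $O(n/\ell)$. Since $\ell\le n$, we can cut $W$ into $O(n/\ell)$ consecutive blocks of weight at most $2$.

Write one block as $B=p_0e^{z_1}p_1\cdots e^{z_q}p_q$, where the $e^{z_i}$ are its errors of level $k$. Then
$$B=e^{b_1}\cdots e^{b_q}\,p_0\cdots p_q,\qquad b_i=\operatorname{Ad}(p_0\cdots p_{i-1})z_i\in\mathfrak g_k.$$
The logarithms of the factors of $B$ have total $\|\cdot\|_\ell$-norm $O(1)$. So (F4) gives $\|b_i\|_\ell\lesssim\ell^{-k}|z_i|$.

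Apply Carathéodory's theorem for cones to the vectors $(b_i,|z_i|)\in\mathfrak g\times\mathbb R$. It gives $\lambda_i\ge0$, at most $\dim\mathfrak g+1$ of them nonzero, with
$$\sum\lambda_ib_i=\sum b_i,\qquad\sum\lambda_i|z_i|=\sum|z_i|\le2(\eta\ell)^k.$$
Let $B'=p_0e^{\lambda_1z_1}p_1\cdots e^{\lambda_qz_q}p_q$. Then
$$B(B')^{-1}=e^{b_1}\cdots e^{b_q}e^{-\lambda_qb_q}\cdots e^{-\lambda_1b_1}.$$
The exponents sum to zero and have total $\|\cdot\|_\ell$-norm $O(\eta^k)$. By (F4), $B=e^yB'$ with $y\in\mathfrak g_{2k}$ and $\|y\|_\ell\lesssim\eta^{2k}$. By (F5), $e^y$ is a product of one error of each level $j$ with $2k\le j\le r$, of mass $O(\eta^{2k}\ell^j)$.

Make this replacement in every block. The product and the letters are unchanged. The mass added at level $j\ge2k$ is $O(n\eta^{2k}\ell^{j-1})$, which is $O(M_{k,j})$ by (2). Only $O(n/\ell)$ errors of level $k$ remain, each of mass at most $2(\eta\ell)^k$.

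**Step 2: replace them by letters.** By (F2), there is a fixed compact set $K\ni1$ with $G_k=(\Lambda\cap G_k)K$. Subdivide the errors of level greater than $k$ so that they have mass at most $1$. Move a carry $f\in K$, initially $1$, through the word from left to right, using three rules.

- At a letter $s$, write $fs=scf$. Here $c=s^{-1}fsf^{-1}$ is a bounded element of $G_{k+1}$. By (F5) it is a product of errors of levels greater than $k$, with total mass $O(1)$.
- At an error $e^z$ of level $j>k$, write $fe^z=e^{\operatorname{Ad}(f)z}f$. By (F5) the first factor is a product of errors of levels at least $j$, with total mass $O(|z|)$.
- At an error $e^z$ of level $k$, write $fe^z=uf'$ with $u\in\Lambda\cap G_k$ and new carry $f'\in K$. By (F1), $u$ is a product of $O(\eta\ell)$ letters.

The final carry is absorbed into $h$. We have added $O((n/\ell)\eta\ell)=O(\eta n)$ letters, and no error of level $k$ remains. The mass at level $j>k$ is
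$$O\Big(n+\sum_{k<i\le j}M_{k,i}\Big)=O(M_{k+1,j}).$$
This proves $(W_{k+1})$. ∎

### Proof of Theorem B

Let $\alpha=\min(\kappa,1/\theta_r)$. Theorem A for $\rho_S$ and $d_P$, together with (1), gives
$$|\rho_S(x,y)-d_\infty(x,y)|\lesssim n^{1-\alpha}\tag{3}$$
for $x,y\in\Gamma$ of length $O(n)$.

Let $\Omega$ be a bounded measurable fundamental domain, so that $G=\bigsqcup_{x\in\Gamma}x\Omega$. For $x$ of length $O(n)$, (1) shows that $x\Omega$ lies within $d_\infty$-distance $O(n^{1-\alpha})$ of $x$. Hence
$$B_\infty(n-Cn^{1-\alpha})\subset S^n\Omega\subset B_\infty(n+Cn^{1-\alpha}).$$
Lebesgue measure on $\mathfrak g$ is a Haar measure for both group laws, and $\operatorname{vol}B_\infty(t)=t^D\operatorname{vol}B_\infty(1)$. This gives the volume estimate.

Since $d_\infty$ is geodesic, it also follows that $\delta_{1/n}S^n$ is at Hausdorff distance $O(n^{-\alpha})$ from $B_\infty(1)$. With (3), this gives $\mathcal D_n=O(n^{-\alpha})$. ∎

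## 4. A lower bound in the free nilpotent group

Let $F$ be free nilpotent of class $r$, with Lie algebra generated by $X,A,B$. Let $d_F$ be the sub-Finsler metric given by the $\ell^1$ norm on their span. Put $\sigma=\exp(X+[A,B])$.

**Proposition 4.1.** *For large $n$, we have $d_F(1,\sigma^n)\ge n+cn^{1-1/\theta_r^{\rm odd}}$.*

This implies Theorem C(1). Take $S=\{1,e^X,e^A,e^B,\sigma\}^{\pm1}$ and $g_n=\sigma^n$. Then $d_\infty=d_F$.

Fix a chain with $k_i=2p_i+1$ for $i\ge1$ and value $\theta=\theta_r^{\rm odd}$. Thus $p_i\ge k_{i-1}$. Put $p_0=1$.

Consider a horizontal path from $1$ to $\sigma^n$, parametrized by arclength on $[0,T]$. Write its control as $\dot xX+\dot aA+\dot bB$. Define a positive measure by $d\nu=dt-dx$. Then
$$\nu([0,T])=T-n,\qquad|da|+|db|\le d\nu.$$

### Auxiliary variables

Define functions of $t$, all vanishing at $t=0$, by
$$\begin{aligned}
da_1&=da,& da_j&=a_{j-1}\,dx&&(2\le j\le p_m),\\
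dw_2&=a_1\,db-dx,\quad& dw_j&=w_{j-1}\,dx&&(k_{i-1}<j\le p_i,\ 1\le i\le m),\\
dw_{k_i}&=Q_i\,dx,& Q_i&:=a_{p_i}^2+w_{p_i}^2&&(1\le i\le m).
\end{aligned}$$
The *weight* of a variable is its index.

We claim that **all these variables vanish at $t=T$**. The system has the form $\dot y=\dot x\hat X(y)+\dot a\hat A(y)+\dot b\hat B(y)$. In each of the three vector fields, the component along a variable of weight $j$ is a polynomial of weighted degree less than $j$. Such fields are complete, and they form a finite-dimensional nilpotent Lie algebra of class at most $r$. They therefore define a right action of $F$, and $y(T)=0\cdot\sigma^n$. Now
$$[\hat A,\hat B]=[\partial_{a_1},a_1\partial_{w_2}]=\partial_{w_2},\qquad\hat X(0)=-\partial_{w_2}.$$
So $\sigma$ fixes $0$, which proves the claim.

If $m=0$, the claim gives $n=\int a_1db\le(T-n)^2$, as required. Assume from now on that $m\ge1$.

For $1\le i\le m$, let $N_i(t)$ be the maximum of $1$ and the numbers $|y(t)|^{1/j}$, where $y$ ranges over the variables of weight $j\le p_i$. Each such variable satisfies $|\dot y|\le2N_i^{j-1}$. Hence $N_i$ is $2$-Lipschitz. Also $Q_i\le2N_i^{k_i-1}$. All constants below are independent of the path.

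**Lemma 4.2.** *There is $c_0>0$ with the following property. Let $J\subset[0,T]$ be an interval containing $t$, of length $N_i(t)/12$, with $1+\nu(J)\le c_0N_i(t)$. Then $\int_{J'}Q_i\,dt\ge c_0N_i(t)^{k_i}$ for either half $J'$ of $J$.*

*Proof.* Otherwise take counterexamples with $c_0\to0$. Then $N=N_i(t)\to\infty$. Divide time and $x,a,b$ by $N$, and divide each variable of weight $j\le p_i$ by $N^j$.

The rescaled variables are uniformly bounded and uniformly Lipschitz on an interval of length $1/12$. One of them has absolute value $1$ at some time. They satisfy the same equations, except that the term $-dx$ in $dw_2$ is multiplied by $1/N$. The controls $(\dot x,\dot a,\dot b)$ tend to $(1,0,0)$ in $L^1$.

A subsequence therefore converges uniformly to a nonzero solution of the system with $dx=dt$ and $\dot a_1=\dot w_2=0$. This solution has $Q_i=0$ on half of the interval.

On that half, differentiating $a_{p_i}=w_{p_i}=0$ shows that $a_j=0$ for $j\le p_i$, and $w_j=0$ for $k_{i-1}\le j\le p_i$. If $i>1$, then $Q_{i-1}=\dot w_{k_{i-1}}=0$, and we repeat the argument. So all the variables vanish on that half. By uniqueness for the limiting ODE they vanish everywhere, a contradiction. ∎

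Fix a smooth function $\chi:\mathbb R\to[0,1]$ that is supported in $[0.1,0.9]$, equals $1$ on $[0.2,0.8]$, and is monotone on each side of $1/2$. For an interval $I=[t_0,t_0+\ell]\subset[0,T]$ with $\nu(I)\le\ell/100$, put
$$\varphi_I(t)=\chi\big((x(t)-x(t_0))/\ell\big)\qquad(t\in I).$$
This function vanishes near the ends of $I$, and equals $1$ on the middle half $I^\circ$ of $I$.

Because $\varphi_I$ is a function of $x$, we can integrate by parts exactly, even though $x$ need not be monotone. If $df_{j+1}=f_j\,dx$ for $0\le j<q$, then $q+1$ integrations by parts give
$$\Big|\int_I\varphi_I\,df_0\Big|\lesssim\ell^{-q-1}\int_I|f_q|\,dt.\tag{4}$$

The next lemma bounds how much of $\int Q_i\,dx$ can be cancelled by backward motion.

**Lemma 4.3.** *Let $I$ have length $\ell$, with $\nu(I)\le\ell/100$ and $N_i\le3\ell$ on $I$. Let $\varphi=\varphi_I$ or $\varphi\equiv1$. Then*
$$\int_{I^\circ}Q_i\,dt+\sup_{I^\circ}N_i^{k_i}\lesssim\Big|\int_I\varphi\,dw_{k_i}\Big|+(1+\nu(I))^{k_i}.$$

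*Proof.* Drop the index $i$. Put $\mathcal E=\int_I\varphi Q\,dt$, $s=1+\nu(I)$ and $K=\max(24,4/c_0)$.

Suppose $t\in I$ and $N(t)\ge Ks$. Let $J$ be the interval of length $N(t)/12\le\ell/4$ that starts at $t$ and points towards the midpoint of $I$. Let $J'$ be its half farther from $t$.

We claim that $\varphi\ge\varphi(t)$ on $J'$. If $J$ points to the right and $t'\in J'$, then
$$x(t')-x(t)\ge N(t)/24-\nu(I)\ge0,\qquad x(t')-x(t_0)\le3\ell/4.$$
If $J$ points to the left, then similarly $x(t')\le x(t)$ and $x(t')-x(t_0)\ge\ell/4-\ell/100$. In both cases the claim follows from the shape of $\chi$.

Lemma 4.2 now gives $\varphi(t)N(t)^k\le\mathcal E/c_0$. Including the points where $N<Ks$, we obtain, on all of $I$,
$$\varphi N^k\le\frac{\mathcal E}{c_0}+(Ks)^k,\qquad\varphi Q\le\frac{2\mathcal E}{c_0Ks}+2(Ks)^{k-1}.$$
Since $dt=dx+d\nu$, the second inequality gives
$$\mathcal E\le\Big|\int_I\varphi\,dw_k\Big|+\frac{\mathcal E}2+2K^{k-1}s^k.$$
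This bounds $\mathcal E$. The first inequality then bounds $\sup_{I^\circ}N^k$. ∎

### Proof of Proposition 4.1

Let $\eta=\omega n^{-1/\theta}$, with $\omega\in(0,1)$ a small constant, and suppose that $T-n\le\eta n$. Implied constants will not depend on $\omega$, and $n$ is taken large in terms of $\omega$.

Put $\ell_m=T$ and $\ell_{i-1}=\eta^{\beta_i}\ell_i$. Then
$$\eta^2\ell_0=\eta^\theta T\in[\omega^\theta,2\omega^\theta].\tag{5}$$
In particular $\eta\ell_i\ge1$ for all $i$. For $i=m,\dots,1$ we find an interval $I_i$ of length $\ell_i$ such that
$$\nu(I_i)\lesssim\eta\ell_i,\qquad\int_{I_i^\circ}Q_i\,dt+\sup_{I_i^\circ}N_i^{k_i}\lesssim(\eta\ell_i)^{k_i}.\tag{6}$$

For $i=m$ take $I_m=[0,T]$. We have $N_m\le1+2T\le3T$ and $w_{k_m}(T)=0$. So Lemma 4.3 with $\varphi\equiv1$ gives (6).

Assume (6) for some $i\ge1$, and put $\ell=\ell_{i-1}$. The interval $I_i^\circ$ contains at least $\ell_i/(4\ell)$ disjoint intervals of length $\ell$. By Markov's inequality one of them, $I$, satisfies $\nu(I)\lesssim\eta\ell$ and
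$$\frac1\ell\int_IQ_i\,dt\lesssim\eta^{k_i}\ell_i^{k_i-1}=\eta^{2k_{i-1}}\ell^{2p_i}.$$
The equality is the definition of $\beta_i$. By Cauchy–Schwarz, the averages of $|w_{p_i}|$ and $|a_{p_i}|$ over $I$ are $O(\eta^{k_{i-1}}\ell^{p_i})$. Then (4), with $q=p_i-k_{i-1}$, gives
$$\Big|\int_I\varphi_I\,dw_{k_{i-1}}\Big|+\Big|\int_I\varphi_I\,da_{k_{i-1}}\Big|\lesssim(\eta\ell)^{k_{i-1}}.\tag{7}$$

Suppose $i>1$. On $I$ we have $N_{i-1}\le N_i\lesssim\eta\ell_i=\eta^{1-\beta_i}\ell=o(\ell)$. So Lemma 4.3 and (7) give (6) for $I_{i-1}=I$.

Suppose $i=1$, so that $\ell=\ell_0$ and $k_0=2$. We have $\int_I\varphi_I\,dx=\ell\int\chi\asymp\ell$. The oscillation of $a_1$ on $I$ is $O(\eta\ell)$, and (7) gives $|\int_I\varphi_Ia_1\,dx|\lesssim(\eta\ell)^2$. Hence $\sup_I|a_1|\lesssim\eta\ell$. Using (7) again,
$$\ell\asymp\int_I\varphi_I\,dx=\int_I\varphi_Ia_1\,db-\int_I\varphi_I\,dw_2\lesssim(\eta\ell)^2.$$
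Thus $\eta^2\ell_0\gtrsim1$. This contradicts (5) when $\omega$ is small enough. ∎

## 5. Almost isometries

A lower bound for $\mathcal D_n$ must rule out all almost isometries, not only the natural one. Write $|g|=d_\infty(1,g)$, and let $\iota_n=\delta_{1/n}:S^n\to G_\infty$. We use the following theorem of Le Donne and Ottazzi [LO]: *an isometry between open subsets of sub-Finsler Carnot groups is the restriction of a global isometry.*

Suppose that $2\mathcal D_n<\varepsilon_n\to0$ along some sequence of integers $n$. Then there are maps $f_n:S^n\to B_\infty(1)$ with
$$|d_\infty(f_nx,f_ny)-\rho_S(x,y)/n|\le\varepsilon_n.\tag{8}$$
By the proof of Theorem B, the maps $\iota_n$ have distortion $o(1)$ and their images converge to $B_\infty(1)$. By Arzelà–Ascoli, along a subsequence $f_n$ converges, relative to $\iota_n$, to a distance-preserving self-map of $B_\infty(1)$. By invariance of domain and [LO], this map extends to an isometry of $G_\infty$.

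Compose $f_n$ with the inverse of this isometry and then with a small left translation. We obtain maps $f_n:S^n\to G_\infty$ that satisfy (8) and
$$f_n(1)=1,\qquad\sup_{x\in S^n}d_\infty(f_nx,\iota_nx)\to0.\tag{9}$$

**Lemma 5.1.** *There is $\tau\in(0,1/4]$ such that the following holds for all large $n$ in the subsequence. Let $\Phi$ be a proper face of $P$, and let $\rho_S(1,x)\le\tau n$. Let $v$ be a product of $j\le\tau n$ generators $s$ with $\pi s\in\Phi$. Put $g=f_n(x)^{-1}*f_n(xv)$. Then:*

1. *$\pi g$ is within $O(\varepsilon_n)$ of $(j/n)\Phi$.*
2. *If the connected subgroup $H\le G_\infty$ generated by $\operatorname{span}\Phi$ is normal, then $d_\infty(g,H)=O(\varepsilon_n)$.*

*Proof.* Consider a facet containing $\Phi$. Let $\xi$ be the linear functional equal to $1$ on that facet, viewed through $\pi$ as a homomorphism on $G$ and on $G_\infty$. We have $\xi\le|\cdot|$ and $\xi\le\rho_S(1,\cdot)$. Equality holds on positive products of directions, respectively generators, belonging to the facet.

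The vertices of the facet span $V_1$. By (F3) there is a product $u=e^{t_1\pi s_1}*\cdots*e^{t_q\pi s_q}$, with $s_i\in S$, $\xi(s_i)=1$, $t_i>0$ and $\sum t_i<1/2$, such that $|\cdot|=\xi$ on a neighbourhood $\mathcal U$ of $u$. Let
$$w=s_1^{\lfloor nt_1\rfloor}\cdots s_q^{\lfloor nt_q\rfloor},\qquad j'=\sum\lfloor nt_i\rfloor.$$
Then $\iota_nw\to u$, $\rho_S(1,w)=j'$ and $\rho_S(1,vw)=j+j'$.

By (9), $h=f_n(x)^{-1}*f_n(xvw)$ is within $o(1)$ of $\iota_n(v)*u$. So $h\in\mathcal U$ if $\tau$ is small and $n$ is large. There are finitely many facets, so one $\tau$ serves for all. By (8),
$$\xi(g)=\xi(h)-\xi(g^{-1}*h)\ge|h|-|g^{-1}*h|\ge j/n-2\varepsilon_n.$$
Also $\big||g|-j/n\big|\le\varepsilon_n$.

Let $\bar\xi$ be the average of these functionals over the facets containing $\Phi$. It equals $1$ on $\Phi$ and is less than $1$ at the other vertices of $P$. We have shown that $|g|-\bar\xi(g)\le3\varepsilon_n$.

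Write the control of a unit speed geodesic from $1$ to $g$ as a convex combination $\sum_p\lambda_p(t)p$ of the vertices of $P$. The last inequality gives
$$\int\sum_{p\notin\Phi}\lambda_p(t)\,dt=O(\varepsilon_n).$$
This implies the first assertion. For the second, let $g'$ be the endpoint of the path with control $\sum_{p\notin\Phi}\lambda_p(t)p$. The two paths agree modulo $H$. So $g\in H*g'$, and $|g'|=O(\varepsilon_n)$. ∎

## 6. Gromov–Hausdorff lower bounds

### Proof of Theorem C(2)

Let $E$ generate the factor $\mathbb R$ of $G=F\times\mathbb R$, and put
$$S=\{1,\ e^{X+[A,B]+E},\ e^{X-E},\ e^{2E},\ e^A,\ e^B\}^{\pm1}.$$
This set generates a lattice, by (F2). The vertices of $P$ are $\pm X\pm E$, $\pm2E$, $\pm A$ and $\pm B$. Therefore $(h,u)\mapsto(h,-u)$ is an isometry of $d_\infty$. We show that $\rho_S$ is far from having this symmetry.

Write $\theta=\theta_r^{\rm odd}$. If the assertion fails, Section 5 applies along a subsequence with $\varepsilon_n=o(n^{-1/\theta})$. Let $j=\lfloor\tau n\rfloor$ and
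$$g_+=(e^{X+[A,B]+E})^j=(\sigma^j,j),\qquad g_-=g_+(e^{-2E})^j=(\sigma^j,-j).$$

Lemma 5.1 for the vertex $X+E$ gives $f_n(g_+)=(h,u)$ with $u=j/n+O(\varepsilon_n)$. Both parts of the lemma apply to the central vertex $-2E$. They show that $f_n(g_+)^{-1}f_n(g_-)$ is within $O(\varepsilon_n)$ of $(1,-2j/n)$. So $f_n(g_-)$ is within $O(\varepsilon_n)$ of $(h,-u)$. By the symmetry and (8),
$$R:=\rho_S(1,g_-)-j\lesssim\varepsilon_nn.$$

On the other hand, take a linear functional equal to $1$ at the vertex $X-E$ and less than $1$ elsewhere on $P$. Its value on $g_-$ is $j$. The only generator projecting to $X-E$ is $e^{X-E}$. Hence $R\ge0$, and a geodesic word for $g_-$ has only $O(R)$ letters other than $e^{X-E}$.

Projecting this word to $F$ gives $d_F(1,\sigma^j)\le j+O(R)$. By Proposition 4.1, $R\gtrsim n^{1-1/\theta}$. This contradicts $\varepsilon_n=o(n^{-1/\theta})$. ∎

### Proof of Theorem D

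Let $\mathfrak l_k$ be the filiform algebra with basis $X,Y_1,\dots,Y_k$ and nonzero brackets $[X,Y_i]=Y_{i+1}$ for $i<k$. Using primes for the second factor, put
$$\mathfrak g=(\mathfrak l_{r-1}\oplus\mathfrak l_r')/\mathbb R(Y_{r-1}-Y_r'),\qquad Z=Y_{r-1}=Y_r'.$$
Let $S=\{1,e^X,e^{Y_1},e^{X'},e^{Y_1'}\}^{\pm1}$. It generates a lattice of class $r$.

Take the $V_k$ to be spanned by the given basis vectors, with $V_r=\mathbb RZ$. The bracket $[X,Y_{r-2}]=Z$ vanishes in the associated graded algebra, which is therefore $\mathfrak l_{r-2}\oplus\mathfrak l_r'$. Let $H$ be the first factor of $G_\infty$. Its homogeneous dimension is $D_H=1+\sum_{i=1}^{r-2}i$. It is the subgroup attached in Lemma 5.1 to the edge of $P$ joining $X$ and $Y_1$.

Suppose the theorem fails for this pair. Then Section 5 applies along a subsequence with
$$n^{-1/(r-1)}\le\varepsilon=\varepsilon_n=o(n^{-1/r}).$$

Let $\mathcal W$ be the set of products of at most $\tau n$ factors from $\{e^X,e^{Y_1}\}$. By Lemma 5.1, $f_n(\mathcal W)$ lies within $O(\varepsilon)$ of a bounded subset of $H$. That subset is covered by $O(\varepsilon^{-D_H})$ balls of radius $\varepsilon$. By (8), there are $O(\varepsilon^{-D_H})$ points $x_i\in\mathcal W$ such that every $v\in\mathcal W$ satisfies $\rho_S(x_i,v)\lesssim\varepsilon n$ for some $i$.

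The set $\mathcal W$ lies in the subgroup $L=\exp\mathfrak l_{r-1}$ of $G$. This subgroup has its own dilation automorphisms $\Delta_t$, for which $Z$ has weight $r-1$. In $G$, however, $Z$ has weight $r$. By (F1), if $y\in L\cap\Gamma$ and $\rho_S(1,y)\lesssim\varepsilon n$, then $\Delta_{1/n}y\in\exp(C\mathcal B)$. Here $\mathcal B$ is the box with half-sides
$$\varepsilon\ \text{ along }X,\qquad\varepsilon^i\ \text{ along }Y_i\ \ (i\le r-2),\qquad n\varepsilon^r\ \text{ along }Z.$$
For large $n$ all these half-sides lie in $[1/n,1]$, and $\operatorname{vol}\mathcal B\asymp\varepsilon^{D_H}n\varepsilon^r$.

By (F3), there is a fixed nonempty open set $\mathcal U\subset L$ consisting of products $e^{t_1v_1}\cdots e^{t_qv_q}$, with $v_i\in\{X,Y_1\}$, $t_i>0$ and $\sum t_i<\tau$. Round each $t_i$ down to a multiple of $1/n$. This shows that every point of $\mathcal U$ has the form $\Delta_{1/n}(v)e^z$, with $v\in\mathcal W$, $z\in\mathfrak l_{r-1}$ and $|z|\lesssim1/n$.

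Multiplying a bounded element by $e^z$ changes its coordinates by $O(1/n)$. Therefore
$$\mathcal U\subset\bigcup_i\Delta_{1/n}(x_i)\exp(C'\mathcal B).$$
Taking Haar measure in $L$ gives
$$0<\operatorname{vol}\mathcal U\lesssim\varepsilon^{-D_H}\cdot\varepsilon^{D_H}n\varepsilon^r=n\varepsilon^r\to0,$$
a contradiction. ∎

## References

- **[BL]** E. Breuillard, E. Le Donne, *On the rate of convergence to the asymptotic cone for nilpotent groups and subFinsler geometry*, Proc. Natl. Acad. Sci. USA 110 (2013); arXiv:1204.1613.
- **[Bo]** C. Bodart, *Intermediate geodesic growth in virtually nilpotent groups*, arXiv:2306.10381.
- **[Gi]** V. Gianella, *On the asymptotics of the growth of nilpotent groups*, doctoral thesis, ETH Zürich, 2017.
- **[Gu]** Y. Guivarc'h, *Croissance polynomiale et périodes des fonctions harmoniques*, Bull. Soc. Math. France 101 (1973).
- **[LNNR]** E. Le Donne, L. Nalon, S. Nicolussi Golo, S.-Y. Ryoo, *Asymptotics of Riemannian Lie groups with nilpotency step 2*, arXiv:2503.00560.
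- **[LNT]** E. Le Donne, S. Nicolussi Golo, A. Tettamanti, *Quantitative versions of Pansu Asymptotic Theorem and of Mitchell Tangent Theorem*, arXiv:2601.21509.
- **[LO]** E. Le Donne, A. Ottazzi, *Isometries of Carnot groups and sub-Finsler manifolds*, J. Geom. Anal. 26 (2016). See also Theorem 6.3 of arXiv:1604.08579.
- **[LPT]** C. Llosa Isenrich, G. Pallier, R. Tessera, *Cone-equivalent nilpotent groups with different Dehn functions*, Proc. Lond. Math. Soc. 126 (2023).
- **[M]** R. Montgomery, *A Tour of Subriemannian Geometries, Their Geodesics and Applications*, AMS, 2002.
- **[P]** P. Pansu, *Croissance des boules et des géodésiques fermées dans les nilvariétés*, Ergodic Theory Dynam. Systems 3 (1983).
- **[R]** M. S. Raghunathan, *Discrete Subgroups of Lie Groups*, Springer, 1972.
- **[St]** M. Stoll, *On the asymptotics of the growth of 2-step nilpotent groups*, J. London Math. Soc. 58 (1998).
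- **[T]** K. Tashiro, *On the speed of convergence to the asymptotic cone for non-singular nilpotent groups*, arXiv:1902.10996.
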